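\documentclass[12pt,reqno,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\boldsymbol 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\SIP}{\text{\normalfont SIP}}
\newcommand{\SEP}{\text{\normalfont SEP}}
\setlist[enumerate]{label={\normalfont(\alph*)}}
\allowdisplaybreaks

\title{\bf\Large Steady state large deviations of the boundary driven\\ inclusion process in dimension two and higher}
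\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the symmetric inclusion process in a $d$-dimensional box or slab whose boundary is coupled to reservoirs of arbitrary densities. For $d\ge2$ we prove a full large deviation principle for the density profile in the non-equilibrium steady state. The rate function is convex. It is the Legendre transform of a pressure which we identify in every dimension: up to a negative factor and a change of variables, it equals the pressure of the boundary driven simple exclusion process. For layered profiles in a slab between two reservoirs, the rate function is the convex envelope of the one-dimensional functional predicted by macroscopic fluctuation theory, and differs from that functional. The proofs rest on bounds for exponentially tilted steady states, which we obtain from orthogonal polynomial duality.
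\end{abstract}

{\small\noindent\textbf{Keywords ---} Symmetric inclusion process; boundary driven systems; non-equilibrium free energy; large deviations; orthogonal polynomial duality; condensation.}

\section{Introduction}

Out of equilibrium, the role of the free energy is played by the large deviation rate function of the density profile in the steady state. For the one-dimensional simple exclusion process ($\SEP$) between two reservoirs, Derrida, Lebowitz and Speer \cite{DLS} computed it and found it to be non-local. Macroscopic fluctuation theory \cite{MFT} derives such functionals from a dynamical large deviation principle. For exclusion processes this route is rigorous in any dimension \cite{BDGJL,BG,Farfan}.

Much less is known for the other classical family of transport models, which contains the symmetric inclusion process ($\SIP$) and the Kipnis--Marchioro--Presutti (KMP) model. Here the occupation variables have only exponential tails while the mobility grows quadratically, and the usual proof of the dynamical principle breaks down. In one dimension, Bertini, Gabrielli and Lebowitz \cite{BGL} formally derived a non-convex free energy. Carinci, Franceschini, Frassek, Giardin\`a and Redig \cite{CFFGR} proved the corresponding formula for the harmonic chain, an integrable member of the family. In dimension $d\ge2$ no exact solution is available. Moreover, Heydecker \cite{Hey} has shown for the KMP model on the torus that the difficulty is then more than technical, because concentrated packets of energy can be displaced instantaneously at finite cost. To our knowledge, no large deviation principle has been established for a non-equilibrium steady state of this family when $d\ge2$.

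Floreani, Redig and Sau \cite{FRS} found orthogonal polynomial dualities for boundary driven $\SIP$ and $\SEP$. They used them to rewrite the moment generating function of the steady state, and suggested this as an approach to large deviations. In this paper we start from their duality and obtain the large deviation principle for $\SIP$ in all dimensions $d\ge2$, arbitrarily far from equilibrium.

\subsection{Main results, related works and organization of the paper}

Our first result (Theorem \ref{thm:tilt}) concerns \emph{exponential tilts} of the steady state. Every tilt below a critical value, which is set by the densest reservoir, has exponential moments at each site, uniformly in the system size. The proof uses orthogonal duality to compare the system with a second one in which the reservoir densities are reflected.

Our second result (Theorem \ref{thm:pressure}) is the existence of the \emph{pressure} in every dimension, together with a variational formula for it and a \emph{reciprocity between inclusion and exclusion}. It follows that the pressure is differentiable for all tilts below the critical value. Changes of variables relating the macroscopic equations of models with quadratic mobility are known at a formal level \cite{TKL,DG}; what is new here is the statement about the particle systems. We treat the finite-volume pressure as an approximate solution of a Hamilton--Jacobi equation and obtain concentration at contact points, an idea developed by Mourrat for mean-field models \cite{DM}.

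Our third and main result (Theorem \ref{thm:LDP}) is the \emph{full large deviation principle} for $d\ge2$, with a \emph{convex rate function}. Tilting alone does not reach all profiles. The missing mass is drawn from the densest reservoir and carried to its destination as a condensate, at a negligible transport cost. This is a microscopic counterpart of the moving spikes of \cite{Hey}, and the matching upper bound shows that the mechanism is optimal.

Finally, for a slab between two reservoirs we obtain \emph{explicit formulas} (Theorem \ref{thm:slab}). The one-dimensional prediction for the pressure holds in every dimension. The prediction for the free energy fails for $d\ge2$ and has to be replaced by its convex envelope.

Section \ref{sec:setting} introduces the models and their dualities. Sections \ref{sec:tilt} to \ref{sec:slab} contain the four results in the above order. Appendix \ref{app} collects elementary estimates for a semilinear heat equation.

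\section{Setting}\label{sec:setting}

\subsection{Boundary driven particle systems}

Fix $1\le d_0\le d$ and let
\[
\Omega=[0,1]^{d_0}\times\T^{d-d_0},\qquad V_N=\{1,\dots,N-1\}^{d_0}\times(\Z/N\Z)^{d-d_0}.
\]
The outer neighbors of $V_N$ form the set $\partial V_N$ of \emph{reservoirs}. A \emph{bond} is a pair $b=(x,y)$ with $y=x+e_i$ and at least one end in $V_N$, and we write $\nabla_bf=f_y-f_x$. A function $f$ on $\Omega$ is identified with $f_x=f(x/N)$.

Fix $\alpha>0$ and a Lipschitz function $\theta:\partial\Omega\to(0,\infty)$. The boundary driven $\SIP$ is the Markov process on $\N_0^{V_N}$ with generator
\begin{equation}\label{eq:gen}
\mathcal Lf(\eta)=\sum_{b=(x,y)}\Big\{c_{xy}\,\big(f(\eta^{x,y})-f(\eta)\big)+c_{yx}\,\big(f(\eta^{y,x})-f(\eta)\big)\Big\},
\end{equation}
where $c_{xy}=\eta_x(1+\eta_y/\alpha)$ and $\eta^{x,y}$ results from moving a particle from $x$ to $y$. At a reservoir $y$ the value $\eta_y:=\alpha\theta_y$ is held fixed. We denote the unique stationary measure by $\mu_N$, and set
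\[
\theta_*=\max_{\partial\Omega}\theta,\qquad\beta_*=\log(1+1/\theta_*),\qquad \pi^N=N^{-d}\sum_{x\in V_N}\eta_x\,\delta_{x/N}.
\]
The $\SEP$ with Lipschitz boundary density $g:\partial\Omega\to(0,1]$ is the process on $\{0,1\}^{V_N}$ given by \eqref{eq:gen} with $c_{xy}=\eta_x(1-\eta_y)$ and $\eta_y:=g_y$ at the reservoirs. Its stationary measure is $\mu^{\SEP}_{N,g}$.

We write $|\eta|=\sum_{x\in V_N}\eta_x$ and $z^\eta=\prod_{x\in V_N}z_x^{\eta_x}$. For a probability measure $\nu$, the generating function and the \emph{tilted measure} are
\[
F_\nu(z)=\nu[z^\eta],\qquad\nu^z(\eta)=z^\eta\,\nu(\eta)/F_\nu(z).
\]

\subsection{Duality}

We recall what we need from \cite[Proposition 2.3, Theorems 3.3 and 4.1]{FRS}, in the reservoir geometry of \cite[Remark 2.2]{FRS}. The dual process $\xi_t$ is a $\SIP$ on $V_N\cup\partial V_N$ in which a particle jumps to each adjacent reservoir at rate one and stays there forever. Its law does not depend on $\theta$. With $(\alpha)_k=\Gamma(\alpha+k)/\Gamma(\alpha)$ and $\vt\ge0$, let
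\begin{gather*}
d_\vt(k,n)=\sum_{l=0}^{k\wedge n}\binom kl(-\vt)^{k-l}\frac{n!}{(n-l)!\,(\alpha)_l},\\
D_\vt(\xi,\eta)=\prod_{x\in V_N}d_\vt(\xi_x,\eta_x)\prod_{y\in\partial V_N}(\theta_y-\vt)^{\xi_y}.
\end{gather*}
Thus $D_0$ is the classical duality function and $D_\vt$ is the orthogonal one. For any non-negative reservoir parameters,
\begin{equation}\label{eq:dual}
\E_\eta[D_\vt(\xi,\eta_t)]=\widehat\E_\xi[D_\vt(\xi_t,\eta)],\qquad
\mu_N[D_\vt(\xi,\cdot)]=\widehat\E_\xi\Big[\prod_{y\in\partial V_N}(\theta_y-\vt)^{\xi_\infty(y)}\Big].
\end{equation}
Put $w(\xi)=\prod_x(\alpha)_{\xi_x}/\xi_x!$. For $s$ near $0$, the binomial series gives
\begin{equation}\label{eq:gf}
\sum_{\xi\in\N_0^{V_N}}w(\xi)\,v^\xi D_\vt(\xi,\eta)=\prod_{x\in V_N}(1-\vt s_x)^\alpha(1+s_x)^{\eta_x},\qquad v_x=\frac{s_x}{1-\vt s_x}.
\end{equation}
In particular, for fixed $N$, a law $\nu$ has a finite exponential moment if and only if $\nu[D_0(\xi,\cdot)]\le C^{|\xi|}$ for some $C$. By \eqref{eq:dual}, this property is preserved by the dynamics and holds for $\mu_N$.

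\section{Orthogonal duality and tilted measures}\label{sec:tilt}

Classical duality bounds the moments of $\mu_N$. Large deviations require such bounds for the tilted measures, which live on events of exponentially small $\mu_N$-probability. The next theorem provides them.

\begin{theorem}[\textsc{bounds for tilted measures}]\label{thm:tilt}
Let $1<\omega\le e^{\beta_*}$. Let $\nu$ be either $\mu_N$ or, more generally, the law at any time of the $\SIP$ started from $\mu_N^y$, where $0<y_x\le e^{\beta_*}/\omega$ for all $x$. Then
\begin{equation}\label{eq:mono}
1\le\frac{F_\nu(z')}{F_\nu(z)}\le\prod_{x\in V_N}\Big(\frac{\omega-z_x}{\omega-z'_x}\Big)^\alpha\qquad\text{whenever }0\le z_x\le z'_x<\omega\text{ for all }x.
\end{equation}
Consequently, for each $\bar z<\omega$ there are $\eps,C>0$, depending only on $\alpha,\omega,\bar z$, such that
\begin{equation}\label{eq:expmom}
\nu^z\Big[\prod_{x\in B}e^{\eps\eta_x}\Big]\le C^{|B|}\qquad\text{for all }B\subset V_N\text{ and }z\in[0,\bar z]^{V_N}.
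\end{equation}
\end{theorem}

For the KMP model, bounds of this kind can be read off from the representation of the steady state as a mixture of product measures \cite{DFG}. We use the following weaker representation.

\begin{definition}[\textsc{dominated measures}]
Let $\vt>0$ and $\omega=1+1/\vt$. A law $\nu$ is \emph{$\vt$-dominated} if there is a positive measure $\lambda$ on $[0,\infty)^{V_N}$ such that, for all $z$ near $(1,\dots,1)$,
\begin{equation}\label{eq:dom}
F_\nu(z)=\int\prod_{x\in V_N}(\omega-z_x)^{-\alpha}\exp\Big(-\frac{\zeta_x}{\omega-z_x}\Big)\,\lambda(\mathrm d\zeta)<\infty.
\end{equation}
\end{definition}

With $z=1+s$ and $v$ as in \eqref{eq:gf}, we have $1/(\omega-z_x)=\vt+\vt^2v_x$. Hence a law $\nu$ with an exponential moment is $\vt$-dominated if and only if there is a random vector $\zeta\ge0$ such that
\begin{equation}\label{eq:dom2}
\sum_\xi w(\xi)\,v^\xi\,\nu[D_\vt(\xi,\cdot)]=\E\big[e^{-\langle v,\zeta\rangle}\big]\qquad\text{for $v$ near }0.
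\end{equation}

\begin{lemma}\label{lem:dom}
The measure $\mu_N$ is $\theta_*$-dominated. Moreover, if $\nu$ is $\vt$-dominated, then:
\begin{enumerate}
\item if $\vt\ge\theta_*$, the law $\nu_t$ at time $t$ of the $\SIP$ started from $\nu$ is $\vt$-dominated;
\item identity \eqref{eq:dom} holds for all $z\in(0,\omega)^{V_N}$;
\item if $\vt'>0$, $\omega'=1+1/\vt'$ and $0<y_x\le\omega/\omega'$ for all $x$, then $\nu^y$ is $\vt'$-dominated.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $\zeta$ as in \eqref{eq:dom2} and $n\in\N$. Let $\eta'_t$ be the $\SIP$ with the \emph{reflected} reservoir parameters $n(\vt-\theta_y)\ge0$. Given $\zeta$, start it from independent Poisson variables of means $n\zeta_x$. Then $\E[(1-v/n)^{\eta'_0}]=\E[e^{-\langle v,\zeta\rangle}]$. Comparing coefficients with the help of \eqref{eq:gf}, we see that
\begin{equation}\label{eq:reflect}
\E[D_0(\xi,\eta'_t)]=(-n)^{|\xi|}\,\nu_t[D_\vt(\xi,\cdot)]
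\end{equation}
holds at $t=0$. Here $D_0$ is formed with the reflected parameters. Thus \eqref{eq:reflect} also holds when $\xi$ has absorbed particles, which we count in $|\xi|$. The two systems have the same dual process, and it conserves $|\xi|$. By \eqref{eq:dual}, identity \eqref{eq:reflect} therefore holds for all $t$.

Let $G(v)$ be the left side of \eqref{eq:dom2} for $\nu_t$. It converges near $0$ and does not depend on $n$. By \eqref{eq:reflect},
\[
\E\big[e^{-\langle v,\eta'_t\rangle/n}\big]=G\big(n(1-e^{-v/n})\big)\xrightarrow[n\to\infty]{}G(v)\qquad\text{for $v$ near }0.
\]
So $\eta'_t/n$ converges in law to a non-negative vector with Laplace transform $G$, which proves (a). For $\vt=\theta_*$, the second identity in \eqref{eq:dual} gives \eqref{eq:reflect} for the two stationary measures. The same argument then shows that $\mu_N$ is $\theta_*$-dominated.

(b) Restrict first to the diagonal $z_x\equiv z$. The left side of \eqref{eq:dom} is a power series with non-negative coefficients, and the right side is analytic along $[1,\omega)$. By Pringsheim's theorem, the series converges for $z<\omega$. Similarly, $\E[e^{-v|\zeta|}]$ is a power series in $-v$ with non-negative coefficients. The left side continues it analytically along the values of $v$ corresponding to $z\in(0,1]$, so it converges there. By monotonicity, both sides of \eqref{eq:dom} are finite on $(0,\omega)^{V_N}$. They are then analytic on this box, and hence equal.

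(c) We have $F_{\nu^y}(z)=F_\nu(yz)/F_\nu(y)$. Put $\delta=\omega/y_x-\omega'\ge0$ and $r=1/(\omega'-z_x)$. Evaluated at $y_xz_x$, the $x$-th factor in \eqref{eq:dom} equals
\[
y_x^{-\alpha}\,r^\alpha\cdot(1+\delta r)^{-\alpha}\exp\Big(-\frac{\zeta_x}{y_x}\,\frac r{1+\delta r}\Big).
\]
The expression after the dot is the Laplace transform in $r$ of a Poisson mixture of Gamma laws, or of a point mass if $\delta=0$. This yields \eqref{eq:dom} for $\nu^y$ with $\omega'$ in place of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tilt}]
By Lemma \ref{lem:dom}, $\nu$ satisfies \eqref{eq:dom} on $(0,\omega)^{V_N}$. Hence $F_\nu(z)\prod_x(\omega-z_x)^\alpha$ is non-increasing in each variable. This gives \eqref{eq:mono}, the case of vanishing $z_x$ following by continuity. For \eqref{eq:expmom}, take $z'_x=e^\eps z_x$ on $B$ and $z'_x=z_x$ elsewhere.
\end{proof}

\begin{remark}[\textsc{general geometries}]
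Only \eqref{eq:dual} and \eqref{eq:gf} were used. Thus \eqref{eq:mono} holds, with exponents $\alpha_x$, on every finite graph with the edge and site disorder of \cite{FRS}.
\end{remark}

\section{The non-equilibrium pressure}\label{sec:pressure}

In this section $d\ge1$ is arbitrary. We study the limits
\[
\Lambda(p)=\lim_{N\to\infty}N^{-d}\log\mu_N\big[e^{\sum_xp_x\eta_x}\big],\qquad
\Lambda^{\SEP}_g(h)=\lim_{N\to\infty}N^{-d}\log\mu^{\SEP}_{N,g}\big[e^{\sum_xh_x\eta_x}\big].
\]
Call a continuous function $a:[0,\infty)\times\Omega\to\R$ an \emph{admissible path} if it vanishes on $\partial\Omega$ and there are times $0=t_0<\dots<t_n$ such that $a$ is smooth on each $[t_j,t_{j+1}]\times\Omega$ and vanishes for $t\ge t_n$. With $\partial_{\mathbf n}$ the outward normal derivative, its \emph{action} is
\[
\mathcal A_g(a)=\int_0^\infty\Big(\int_\Omega\Phi(\partial_ta-\Delta a,\nabla a)+\int_{\partial\Omega}g\,\partial_{\mathbf n}a\Big)\dd t,
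\]
where $\Phi$ is the convex function
\[
\Phi(m,q)=\max_{0\le\gamma\le1}\big\{\gamma m+\gamma(1-\gamma)|q|^2\big\}.
\]

\begin{theorem}[\textsc{pressure and inclusion--exclusion reciprocity}]\label{thm:pressure}
Let $\vt\ge\theta_*$ and $g=\theta/\vt$. For $p\in C(\Omega)$ with $\max p<\log(1+1/\vt)$, put $a^p=-\log\big(1-\vt(e^p-1)\big)$.
\begin{enumerate}
\item The limits $\Lambda(p)$ and $\Lambda_g^{\SEP}(-a^p)$ exist, and
\begin{equation}\label{eq:recip}
\Lambda(p)=-\alpha\,\Lambda^{\SEP}_g(-a^p).
\end{equation}
\item If $p$ is smooth and vanishes near $\partial\Omega$, then
\begin{equation}\label{eq:var}
\Lambda(p)=-\alpha\,\inf\{\mathcal A_g(a):\ a\text{ admissible},\ a(0,\cdot)=a^p\}.
\end{equation}
Moreover $|\Lambda(p)-\Lambda(p')|\le\alpha\|a^p-a^{p'}\|_{L^1}$, so that \eqref{eq:var} determines $\Lambda$.
\item For $f\in C(\Omega)$ of small supremum norm, and with $C$ locally bounded in $p$,
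\[
0\le\Lambda(p+f)+\Lambda(p-f)-2\Lambda(p)\le C\|f\|_{L^2}^2 .
\]
In particular, $\Lambda$ is differentiable on every finite-dimensional section of $\{\max p<\beta_*\}$.
\end{enumerate}
\end{theorem}

We prove the theorem by showing that, in suitable variables, the two models have the same properties, and that these properties determine the limit.

\subsection{A common equation for inclusion and exclusion}

Let $a\in\R^{V_N}$, extended by $0$ to $\partial V_N$. For $\SEP$, set
\[
P_N(a)=-\log F_{\mu^{\SEP}_{N,g}}(z),\qquad z_x=e^{-a_x},\qquad X_x=\eta_x .
\]
For $\SIP$, set
\[
P_N(a)=\frac1\alpha\log F_{\mu_N}(z),\qquad z_x=1+\frac{1-e^{-a_x}}\vt,\qquad X_x=\frac{e^{-a_x}}{\alpha\vt z_x}\,\eta_x .
\]
In both cases $\E^a$ denotes expectation under the stationary measure tilted by $z$, and $X_y=g_y$ at the reservoirs. For $\SIP$, the choice $a=a^p$ gives $z=e^p$.

The definition for $\SIP$ requires $a_x>-\log(1+\vt)$. However, by \eqref{eq:dual} and \eqref{eq:gf}, multiplying $\theta$ and $\vt$ by the same constant does not change $P_N$ near $a=0$. By analyticity it does not change $P_N$ anywhere in the common domain. So $P_N$ extends to $\R^{V_N}$. When working on a set $\{\|a\|_\infty\le A\}$, we assume without loss of generality that $\log(1+\vt)>A$.

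\begin{lemma}\label{lem:common}
For both models and $\|a\|_\infty\le A$, the following holds with $C$ independent of $N$.
\begin{enumerate}
\item $\gamma_x:=\E^a[X_x]$ equals $\partial P_N/\partial a_x$ and lies in $[0,1]$. Also $\E^a[X_x^2]\le C$.
\item $\operatorname{Hess}P_N(a)\ge-C$. If $\operatorname{Hess}P_N(a)\le K$ with $K\ge1$, then the covariance matrix of $X$ under $\E^a$ is at most $CK$.
\item With $\gamma_y=g_y$ at the reservoirs,
\begin{equation}\label{eq:HJN}
\sum_{b=(x,y)}\Big\{-\sinh(\nabla_ba)\,\nabla_b\gamma+(\cosh\nabla_ba-1)\,\E^a[2X_xX_y-X_x-X_y]\Big\}=0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is clear for $\SEP$. For $\SIP$, apply Theorem \ref{thm:tilt} with $\omega=1+1/\vt$, noting that $\omega-z_x=e^{-a_x}/\vt$.

(b) For $\SIP$, the Hessian is $\alpha\operatorname{Cov}(X)$ plus a bounded diagonal matrix. For $\SEP$ it is $-\operatorname{Cov}(X)$, and we use the theory of strongly Rayleigh measures \cite{BBL}. This class contains the product Bernoulli measures. It is closed under products, marginals, tilts, limits, and the exchange of two sites with any given probability. Its members have non-positive pair correlations. A reservoir update is an exchange with an auxiliary Bernoulli site, so by Trotter's formula $\mu_{N,g}^{\SEP}$ and its tilts belong to the class. Splitting $f$ into positive and negative parts then gives $\operatorname{Var}(\sum_xf_x\eta_x)\le\sum_xf_x^2$.

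(c) With $\delta=\nabla_ba$, the contribution of the bond $b=(x,y)$ to $z^{-\eta}\mathcal Lz^\eta$ is
\[
X_x(1-e^{-\delta})+X_y(1-e^\delta)+X_xX_y\,(2\cosh\delta-2),
\]
multiplied by $\alpha$ for $\SIP$ and by $-1$ for $\SEP$. Stationarity gives $\E^a[z^{-\eta}\mathcal Lz^\eta]=0$, which is \eqref{eq:HJN}.
\end{proof}

\subsection{Local equilibrium of the tilted measures}

To close \eqref{eq:HJN} we must express $\E^a[X_xX_y]$ through block averages. This is needed at a fixed time, whereas the usual one-block estimate concerns time averages. Let $X^\ell_x=\ell^{-1}\sum_{0\le j<\ell}X_{x+je_1}$. In sums over $x$, terms involving sites outside $V_N$ are omitted.

\begin{lemma}\label{lem:loceq}
Let $a=a^N$ be uniformly bounded, with $\sum_b|\nabla_ba|=o(N^d)$. Then, for both models, all $\psi\in C(\Omega)$ and all $i\le d$,
\[
\lim_{\ell\to\infty}\limsup_{N\to\infty}\Big|N^{-d}\sum_x\psi_x\,\E^a\big[X_xX_{x+e_i}-(X_x^\ell)^2\big]\Big|=0.
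\]
\end{lemma}

\begin{proof}
Expand the square and use the moment bound of Lemma \ref{lem:common}(a). It then suffices to show that, for fixed $r,r'\in\Z^d\setminus\{0\}$,
\begin{equation}\label{eq:exch}
N^{-d}\sum_x\psi_x\,\E^a[\eta_x\eta_{x+r}-\eta_x\eta_{x+r'}]\longrightarrow0 .
\end{equation}
Here the weights $\psi_x\in[-1,1]$ may depend on $N$, satisfy $\sum_b|\nabla_b\psi|=o(N^d)$, and vanish within distance $\log N$ of $\partial V_N$. We treat $\SIP$ first.

\emph{Step 1: the recent past of a tilted configuration.} Fix $T>0$ and let $\PP$ be the law of the stationary process on $[0,T]$. Time is not rescaled. Define
\[
\mathrm d\Q=\frac{z^{\eta_T}}{F_{\mu_N}(z)}\dd\PP,\qquad\mathrm d\Q'=\frac{z^{\eta_0}}{F_{\mu_N}(z)}\dd\PP .
\]
Under $\Q$ the final configuration has law $\mu_N^z$, while $\Q'$ is the $\SIP$ started from $\mu_N^z$. We claim that the relative entropy satisfies
\begin{equation}\label{eq:ent}
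H(\Q|\Q')=o(N^d).
\end{equation}
The $z_x$ lie in a fixed compact subset of $(0,e^{\beta_*})$. We can therefore choose $1<\bar z<\omega<e^{\beta_*}$ and $\delta>0$ with $z_x^{1+\delta}\le\bar z$ and $z_x^{-\delta}\le e^{\beta_*}/\omega$. Let $Y(t)=\log\E_\PP[z^{-\delta\eta_0}z^{(1+\delta)\eta_t}]$. By Jensen's inequality,
\[
\delta\,H(\Q|\Q')=\E_\Q\big[\log z^{\delta(\eta_T-\eta_0)}\big]\le Y(T)-Y(0).
\]
Put $\tilde z=z^{1+\delta}$ and $y=z^{-\delta}$, and let $\nu$ be the law at time $t$ of the $\SIP$ started from $\mu_N^y$. Then $Y'(t)=\nu^{\tilde z}[\tilde z^{-\eta}\mathcal L\tilde z^\eta]$. By \eqref{eq:expmom}, this is at most $C\sum_b|\nabla_ba|$, and \eqref{eq:ent} follows.

\emph{Step 2: tails.} Summing \eqref{eq:expmom} over the possible sets $B=\{x:\eta_x\ge R\}$ gives, for some $c>0$ and all $R\ge0$,
\[
\mu_N^z\Big[\exp\Big(c\sum_x\eta_x\1_{\{\eta_x\ge R\}}\Big)\Big]\le(1+Ce^{-cR})^{|V_N|}.
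\]
By \eqref{eq:ent} applied on $[t,T]$, the $\Q$-law of $\eta_t$ has entropy $o(N^d)$ relative to $\mu_N^z$. The entropy inequality yields, uniformly in $t\le T$,
\begin{equation}\label{eq:tail}
N^{-d}\sum_x\E_\Q\big[\eta_t(x)\1_{\{\eta_t(x)\ge R\}}\big]\le Ce^{-cR}+o(1),
\end{equation}
with $c$ and $C$ independent of $T$ and $R$.

\emph{Step 3: two dual particles.} Let $D^R(x,y)=\alpha^2D_0(\delta_x+\delta_y,\eta\wedge R)$, which equals $(\eta_x\wedge R)(\eta_y\wedge R)$ for $x\ne y$. Define
\[
U_r(\eta)=\sum_x\psi_xD^R(x,x+r),\qquad u_t(r)=N^{-d}\,\E_\Q[U_r(\eta_t)],\qquad r\in\Z^d.
\]
By \eqref{eq:tail}, $\limsup_N|u_t(r)|\le C$, with $C$ independent of $R,T,t,r$.

The jumps of $U_r$ are bounded by $C_R$ and occur at total rate at most $C_R(N^d+|\eta|)$. Let $M_t=U_r(\eta_t)-U_r(\eta_0)-\int_0^t\mathcal LU_r(\eta_s)\dd s$. For $|\lambda|\le1$ and a suitable $C_R$, the process
\[
\exp\Big(\lambda M_t-C_R\lambda^2\int_0^t(N^d+|\eta_s|)\dd s\Big)
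\]
is a $\Q'$-supermartingale. The entropy inequality, \eqref{eq:ent} and \eqref{eq:tail} give $\limsup_NN^{-d}|\E_\Q M_t|\le C_RT|\lambda|$. Hence $\E_\Q M_t=o(N^d)$.

Let $n$ be the number of particles at $x$, $y$ and their neighbors. If $n<R$, then by duality $\mathcal LD^R(x,y)$ equals the two-particle dual generator applied to $D^R$ at $(x,y)$. In general both quantities are bounded by $CR^2(1+n)$. Using \eqref{eq:tail} and the slow variation of $\psi$, we obtain
\begin{equation}\label{eq:rel}
\limsup_N\Big|u_t(r)-u_0(r)-\int_0^t\mathcal Gu_s(r)\dd s\Big|\le CTR^2e^{-cR}.
\end{equation}
Here $\mathcal G$ generates the difference of two dual particles on $\Z^d$. This walk jumps to each neighbor at rate $2$, with an additional rate $2/\alpha$ for jumps onto the origin. Let $q_t$ be its transition kernel. Duhamel's formula and bounded convergence give
\[
\limsup_N|u_T(r)-u_T(r')|\le C\,\|q_T(r,\cdot)-q_T(r',\cdot)\|_{\ell^1}+C_TR^2e^{-cR}.
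\]
The first term vanishes as $T\to\infty$. For $d\le2$ this is Orey's theorem, since the walk is irreducible and recurrent. For $d\ge3$, after a large time the walk agrees forever with a simple random walk with probability close to one, and continuous-time simple random walks can be coupled successfully.

Let $R\to\infty$ and then $T\to\infty$. The truncation at the final time is removed by \eqref{eq:expmom}, and we obtain \eqref{eq:exch}.

For $\SEP$ all variables are bounded. Step 1 then holds without Theorem \ref{thm:tilt}, and no truncation is needed. The difference of two stirring particles is an irreducible walk on $\Z^d\setminus\{0\}$ which differs from simple random walk only next to the origin, so Step 3 applies as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pressure}}

Fix one of the two models. Extend $g$ to a Lipschitz function $\Omega\to[0,1]$, and for $K\in\N$ define
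\begin{equation}\label{eq:supconv}
P^K_N(a)=\max_{h\in\R^{V_N}}\Big\{P_N(a+h)-\sum_xg_xh_x-\frac K2\sum_xh_x^2\Big\}.
\end{equation}
By Lemma \ref{lem:common}(a), $P_N$ and $P_N^K$ are $1$-Lipschitz in $\ell^1$, and $0\le P_N^K-P_N\le N^d/K$. Every subsequence therefore has a further subsequence along which $N^{-d}P_N\to P$ and $N^{-d}P_N^K\to P^K$ pointwise on $C(\Omega)$, for all $K$. The limit $P$ is $1$-Lipschitz in $L^1$ and $P(0)=0$. We shall prove that
\begin{equation}\label{eq:goal}
P(a_0)=-\inf\{\mathcal A_g(a):\ a\text{ admissible},\ a(0,\cdot)=a_0\}
\end{equation}
for every smooth $a_0$ vanishing near $\partial\Omega$.

Let $\mathcal D$ be the set of smooth functions on $\Omega$ that vanish on $\partial\Omega$. For $a\in\mathcal D$ and measurable $\gamma:\Omega\to[0,1]$, put
\[
\mathcal H(a,\gamma)=\int_\Omega\big(\gamma\Delta a-\gamma(1-\gamma)|\nabla a|^2\big)-\int_{\partial\Omega}g\,\partial_{\mathbf n}a .
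\]
The equation $\mathcal H=0$ is the stationary Hamilton--Jacobi equation of macroscopic fluctuation theory in the present variables. For $a\in\mathcal D$, summation by parts gives
\begin{equation}\label{eq:sbp}
-N^{2-d}\sum_b\sinh(\nabla_ba)\,\nabla_b\gamma=N^{-d}\sum_x\gamma_x\,\Delta a(x/N)-\int_{\partial\Omega}g\,\partial_{\mathbf n}a+o(1),
\end{equation}
uniformly in $\gamma\in[0,1]^{V_N}$, extended by $g$ to the reservoirs.

\subsubsection{The lower bound in \eqref{eq:goal}}

Let $a$ be admissible. Fix a time $t$ other than the $t_j$, and let $\gamma_x=\E^{a_t}[X_x]$ and $\gamma^\ell_x=\E^{a_t}[X_x^\ell]\in[0,1]$. Combine \eqref{eq:HJN}, \eqref{eq:sbp}, Lemma \ref{lem:loceq} and the inequality $\E^{a_t}[(X_x^\ell)^2]\ge(\gamma_x^\ell)^2$. In linear terms, $\gamma$ may be replaced by $\gamma^\ell$. We get
\[
N^{-d}\sum_x\big(\gamma_x^\ell\Delta a_t-\gamma_x^\ell(1-\gamma_x^\ell)|\nabla a_t|^2\big)(x/N)-\int_{\partial\Omega}g\,\partial_{\mathbf n}a_t\le o(1)
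\]
as $N\to\infty$ and then $\ell\to\infty$. Since $\frac{\mathrm d}{\mathrm dt}P_N(a_t)=\sum_x\gamma_x\,\partial_ta_t(x/N)$, the definition of $\Phi$ yields
\[
\limsup_NN^{-d}\frac{\mathrm d}{\mathrm dt}P_N(a_t)\le\int_\Omega\Phi(\partial_ta-\Delta a,\nabla a)+\int_{\partial\Omega}g\,\partial_{\mathbf n}a .
\]
The derivative on the left is uniformly bounded after division by $N^d$. Integrating in time gives $-P(a_0)\le\mathcal A_g(a)$.

\subsubsection{The upper bound in \eqref{eq:goal}}

We now need the block variances to be small. This holds at the maximizers of \eqref{eq:supconv}.

\begin{lemma}\label{lem:contact}
Let $\mathcal D_A=\{a\in\mathcal D:\|a\|_\infty+\|\nabla a\|_\infty\le A\}$. There is $C=C(A)$ with the following property. For each $K\ge C$ and $a\in\mathcal D_A$ there exists $\gamma:\Omega\to[0,1]$ such that, for all $a'\in\mathcal D_A$,
\begin{align}
P^K(a')&\ge P^K(a)+\int_\Omega\gamma\,(a'-a)-C\|a'-a\|_\infty^2,\label{eq:c1}\\
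\mathcal H(a',\gamma)&\ge-C/K-CK\|\nabla(a'-a)\|_\infty.\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
Let $h$ be a maximizer in \eqref{eq:supconv} and $\gamma^N_x=\E^{a+h}[X_x]$. The first order condition is
\[
\gamma^N=g+Kh .
\]
This identity also holds at the reservoirs, where $h=0$. In particular $|h_x|\le1/K$. The second order condition is $\operatorname{Hess}P_N(a+h)\le K$.

Let $m_b=\E^{a+h}[2X_xX_y-X_x-X_y]$, so that $|m_b|\le C$, and define
\[
\mathcal E(f)=N^{2-d}\sum_b\big\{-\sinh(\nabla_bf)\,\nabla_b\gamma^N+(\cosh\nabla_bf-1)\,m_b\big\},\qquad
\chi^2=N^{2-d}\sum_b(\nabla_bh)^2 .
\]
By \eqref{eq:HJN}, $\mathcal E(a+h)=0$. We insert $\nabla_b\gamma^N=\nabla_bg+K\nabla_bh$ and use $\sinh'\ge1$, the bound $|\nabla_ba|+|\nabla_bg|\le C/N$, and the Cauchy--Schwarz inequality. This gives
\[
(K-C)\chi^2-C\chi\le\mathcal E(a)-\mathcal E(a+h)=\mathcal E(a)\le C(1+K\chi).
\]
For $K$ large it follows that $\chi\le C$ and $\mathcal E(a)\ge-C/K$.

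Thus $N^{2-d}\sum_b(\nabla_b\gamma^N)^2\le CK^2$. Along a subsequence, the step functions $\gamma^N$ converge in $L^2(\Omega)$ to some $\gamma$. Since $\chi\le C$, Lemma \ref{lem:loceq} applies to $a+h$. By Lemma \ref{lem:common}(b), the variance of $X_x^\ell$ under $\E^{a+h}$ is at most $CK/\ell$. Together with \eqref{eq:sbp}, these facts give $\mathcal E(a')\to\mathcal H(a',\gamma)$ for every $a'\in\mathcal D$. As $|\mathcal E(a')-\mathcal E(a)|\le CK\|\nabla(a'-a)\|_\infty$ on $\mathcal D_A$, we obtain \eqref{eq:c2}.

For \eqref{eq:c1}, use the same $h$ as a competitor in $P_N^K(a')$ and apply $\operatorname{Hess}P_N\ge-C$.
\end{proof}

Fix $T>0$, a large $K$, and a small $\tau$ with $T/\tau\in\N$. We build a path from $a_0$ step by step. Given $a_{j\tau}$, let $\gamma_j$ be provided by Lemma \ref{lem:contact}. Choose a smooth $\tilde\gamma_j:\Omega\to[0,1]$, equal to $1/2$ near $\partial\Omega$, with $\|\tilde\gamma_j-\gamma_j\|_{L^1}\le\tau$. On $[j\tau,(j+1)\tau]$ solve
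\[
\partial_ta=\Delta a+(2\tilde\gamma_j-1)|\nabla a|^2,\qquad a=0\text{ on }\partial\Omega .
\]
By Lemma \ref{lem:pde}, the path stays in a set $\mathcal D_A$ with $A$ depending only on $a_0$. Within one step, $a$ varies by at most $C_T\tau^{3/4}$ and $\nabla a$ by at most $C_T\tau^{1/4}$.

The maximum defining $\Phi(\partial_ta-\Delta a,\nabla a)$ is attained at $\tilde\gamma_j$. Hence, by \eqref{eq:c2},
\begin{align*}
\int_\Omega\gamma_j\,\partial_ta
&=\int_\Omega\big(\gamma_j(\partial_ta-\Delta a)+\gamma_j(1-\gamma_j)|\nabla a|^2\big)+\int_{\partial\Omega}g\,\partial_{\mathbf n}a+\mathcal H(a_t,\gamma_j)\\
&\ge\int_\Omega\Phi(\partial_ta-\Delta a,\nabla a)+\int_{\partial\Omega}g\,\partial_{\mathbf n}a-\frac CK-C_TK\tau^{1/4}.
\end{align*}
Integrate in time and sum \eqref{eq:c1} over the steps. The action of the path on $[0,T]$ is then at most
\[
P^K(a_T)-P^K(a_0)+CT/K+C_TK\tau^{1/4}.
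\]
Complete the path by interpolating linearly from $a_T$ to $0$. If this is done fast enough, it adds at most $\|a_T\|_{L^1}+\tau$ to the action. Since $\|a_T\|_\infty\le Ce^{-cT}$ by Lemma \ref{lem:pde}, we have found an admissible path with
\[
\mathcal A_g(a)\le-P(a_0)+Ce^{-cT}+C(T+1)/K+C_TK\tau^{1/4}.
\]
Letting $\tau\to0$, $K\to\infty$ and $T\to\infty$, in this order, proves \eqref{eq:goal}.

\subsubsection{Conclusion}

Formula \eqref{eq:goal} and the $L^1$ Lipschitz bound determine $P$ on $C(\Omega)$. So $P$ depends neither on the subsequence nor on the model. This proves (a) and (b), with
\[
\Lambda(p)=\alpha P(a^p),\qquad\Lambda^{\SEP}_g(-a)=-P(a).
\]
Both $\Lambda$ and $\Lambda_g^{\SEP}$ are limits of convex functions. Hence $\Lambda$ is convex and $P$ is concave, and
\[
0\le\Lambda(p+f)+\Lambda(p-f)-2\Lambda(p)\le2\alpha\Big[P\Big(\frac{a^{p+f}+a^{p-f}}2\Big)-P(a^p)\Big]\le C\|f\|_{L^2}^2 .
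\]
This proves (c).\qed

\section{Large deviations of the density profile}\label{sec:LDP}

Let $\mathcal M$ be the space of finite positive measures on $\Omega$ with the weak topology, and define
\begin{equation}\label{eq:I}
I(\pi)=\sup\big\{\pi(p)-\Lambda(p):\ p\in C(\Omega),\ \max p<\beta_*\big\}.
\end{equation}

\begin{theorem}[\textsc{steady state large deviations}]\label{thm:LDP}
Let $d\ge2$. Under $\mu_N$, the empirical measure $\pi^N$ satisfies the large deviation principle in $\mathcal M$ with speed $N^d$ and the good convex rate function $I$. That is, for every Borel set $B\subset\mathcal M$,
\[
-\inf_{B^\circ}I\le\liminf_N\frac{\log\mu_N(\pi^N\in B)}{N^d}\le\limsup_N\frac{\log\mu_N(\pi^N\in B)}{N^d}\le-\inf_{\overline B}I .
\]
If $\pi=\pi_{\rm ac}+\pi_{\rm s}$ is the Lebesgue decomposition, then $I(\pi)=I(\pi_{\rm ac})+\beta_*\,\pi_{\rm s}(\Omega)$.
\end{theorem}

Thus a condensate costs $\beta_*$ per unit mass wherever it is placed, even next to the most dilute reservoir. We first establish the transport estimate behind this fact.

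\subsection{Transport of a condensate}

Let $\Gamma=(x_1,\dots,x_L)$ be a self-avoiding lattice path in $V_N$ with $L=O(N)$. Assume that $x_1$ is adjacent to exactly one reservoir, with parameter $\theta_0$, and that no other site of $\Gamma$ is adjacent to a reservoir. The \emph{shell} of $\Gamma$ is the set of its neighbors in $V_N\setminus\Gamma$, and the \emph{tube} is the union of $\Gamma$ and its shell.

The \emph{tube process} performs only the transitions of \eqref{eq:gen} across bonds with an end in $\Gamma$. It is reversible for $w(\xi)e^{-\beta_0|\xi|}$, where $\beta_0=\log(1+1/\theta_0)$. Put $k=N^{d/3}$, fix $C_0\ge1$, and let $\mathcal K_t$ be the transition kernel of the tube process killed at rate
\[
W(\xi)=C_0\Big(k^2+\sum_{v\in\text{shell}}\xi_v^2\Big).
\]

\begin{lemma}\label{lem:tube}
Let $d\ge2$, $m>0$, $M=\lfloor mN^d\rfloor$ and $t=N^{1/2}$. Then
\[
\mathcal K_t(0,M\delta_{x_L})\ge\exp\big(-\beta_0M-o(N^d)\big).
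\]
\end{lemma}

\begin{proof}
We estimate the reversed motion, using a discrete form of Moser's logarithmic energy estimate \cite{Moser}. Let $\tau$ be the hitting time of the empty configuration, and
\[
\phi(\xi)=\log\E_\xi\Big[\exp\Big(-\int_0^\tau W(\xi_s)\dd s\Big)\Big].
\]
Then $\phi(0)=0$ and, with $c(\xi,\xi')$ the jump rates,
\begin{equation}\label{eq:super}
\sum_{\xi'}c(\xi,\xi')\big(e^{\phi(\xi')-\phi(\xi)}-1\big)\le W(\xi)\qquad\text{for all }\xi.
\end{equation}
Positive rates are bounded below, and on $\{|\xi|\le M\}$ both $W$ and the total rate are at most $CN^{2d}$. So \eqref{eq:super} shows that
\begin{equation}\label{eq:crude}
\text{a transition within }\{|\xi|\le M\}\text{ changes $\phi$ by at most }C\log N .
\end{equation}

We shall sum \eqref{eq:super} against weights $\varrho(\xi)$, retaining only a set of transitions that is closed under reversal. For a retained pair $\xi\leftrightarrow\xi'$, write
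\[
q=\varrho(\xi)c(\xi,\xi'),\qquad q'=\varrho(\xi')c(\xi',\xi),\qquad Z=\phi(\xi')-\phi(\xi).
\]
If $W'(\xi)$ is the total rate of the discarded transitions, then
\begin{equation}\label{eq:sum}
\sum_{\text{retained pairs}}\big\{q(e^Z-1)+q'(e^{-Z}-1)\big\}\le\sum_\xi\varrho(\xi)\big(W(\xi)+W'(\xi)\big).
\end{equation}
With $Z_0=\frac12\log(q'/q)$, the summand equals $2\sqrt{qq'}\,(\cosh(Z-Z_0)-1)-(\sqrt q-\sqrt{q'})^2$. Since $\sqrt{qq'}\,Z_0^2\le(\sqrt q-\sqrt{q'})^2$, we have
\begin{equation}\label{eq:pair}
q(e^Z-1)+q'(e^{-Z}-1)\ge\tfrac12\sqrt{qq'}\,Z^2-2(\sqrt q-\sqrt{q'})^2 .
\end{equation}

\emph{Step 1: moving the condensate by one site.} Let $x,y$ be consecutive sites of $\Gamma$, let $S$ be the set of their other neighbors in $V_N$, and put $j=\sum_{v\in S}\xi_v$. Let $\varrho$ be the probability proportional to $e^{-j/k}$ on configurations of $M$ particles supported on $\{x,y\}\cup S$. Under $\varrho$, the law $\varrho_S$ of $(\xi_v)_{v\in S}$ is at most $Ck^{-|S|}e^{-j/k}$. Given these variables, $\xi_x$ is uniform on $\{0,\dots,M-j\}$.

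Retain the transitions across the bonds inside $V_N$ that meet $\{x,y\}$. For a jump from $u$ to $v$,
\[
\frac{q'}q=\frac{\varrho(\xi')}{\varrho(\xi)}\cdot\frac{\xi_v+1}{\xi_v+\alpha}\cdot\frac{\xi_u+\alpha-1}{\xi_u},
\]
and therefore
\begin{equation}\label{eq:hell}
(\sqrt q-\sqrt{q'})^2\le C\varrho(\xi)\Big\{\frac{\xi_u+1}{\xi_v+1}+\frac{\xi_v+1}{\xi_u+1}+\frac{(\xi_u+1)(\xi_v+1)}{k^2}\,\1_{\{u\in S\text{ or }v\in S\}}\Big\}.
\end{equation}
Since $M\le Ck^3$, the sum of \eqref{eq:hell} over all retained pairs is at most $Ck^2\log N$. The right side of \eqref{eq:sum} is at most $Ck^2$, with an extra $CM$ if $x_1\in\{x,y\}$. Apart from that exceptional step, \eqref{eq:pair} gives
\[
\sum_{\text{retained pairs}}\sqrt{qq'}\,Z^2\le Ck^2\log N .
\]

Fix the configuration on $S$ and move the other $M'=M-j$ particles from $x$ to $y$ one at a time. Let $Z_1,\dots,Z_{M'}$ be the increments of $\phi$. For the $i$-th move, $\sqrt{qq'}\ge c\,\varrho_S\,i(M'+1-i)/(M'+1)$. By the Cauchy--Schwarz inequality,
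\[
\sum\varrho_S\sum_i|Z_i|\le\big(Ck^2\log N\big)^{1/2}\Big(\sum\varrho_S\sum_i\frac{M'+1}{i(M'+1-i)}\Big)^{1/2}\le Ck\log N .
\]
The two ends of this sequence of moves are within $2j$ transitions of $M\delta_x$ and $M\delta_y$, and $j$ has mean at most $Ck$. By \eqref{eq:crude},
\[
|\phi(M\delta_x)-\phi(M\delta_y)|\le Ck\log N .
\]
For the exceptional step, the same argument gives the bound $Ck^{3/2}\log N$.

\emph{Step 2: discharging the condensate.} Let $x=x_1$, let $S$ be the set of its neighbors in $V_N$, and define $j$ as before. On configurations of at most $M$ particles supported on $\{x\}\cup S$, take
\[
\varrho(\xi)=\frac{\varrho_S}{\xi_x+1},\qquad\varrho_S=k^{-|S|}e^{-j/k}.
\]
The total mass of $\varrho_S$ is bounded above and below. Retain the transitions across bonds at $x$ that stay in this set of configurations. The right side of \eqref{eq:sum} is at most $Ck^2\log N$; the discarded creations at $x$ when $|\xi|=M$ contribute only $O(1)$. For the bonds between $x$ and $S$, \eqref{eq:hell} still holds and again sums to at most $Ck^2\log N$.

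For the reservoir transition from $\xi_x=i$ to $\xi_x=i+1$,
\[
q'-q=\varrho_S\Big((1+\theta_0)\frac{i+1}{i+2}-\theta_0\frac{i+\alpha}{i+1}\Big)=\varrho_S\Big(1+O\Big(\frac1{i+1}\Big)\Big).
\]
By $e^Z\ge1+Z$ and \eqref{eq:crude}, this pair contributes at least $-\varrho_SZ-C\varrho_S(\log N)/(i+1)$ to \eqref{eq:sum}. The increments $Z$ telescope in $i$. Correcting both ends by \eqref{eq:crude} as in Step 1, we obtain
\[
\phi(M\delta_{x_1})\ge-Ck^2\log N .
\]

\emph{Step 3: time reversal.} The two steps give $\phi(M\delta_{x_L})\ge-C(Nk+k^2)\log N$. Since $d\ge2$,
\[
(Nk+k^2)\log N=o(k^2t)\qquad\text{and}\qquad k^2t=N^{2d/3+1/2}=o(N^d).
\]
As $W\ge k^2$, the event $\{\tau>t\}$ contributes at most $e^{-k^2t}$ to $e^{\phi(M\delta_{x_L})}$, which is negligible. Remaining in the empty state from time $\tau$ to time $t$ costs a factor at least $e^{-Ck^2t}$. Hence $\mathcal K_t(M\delta_{x_L},0)\ge e^{-o(N^d)}$. By reversibility,
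\[
\mathcal K_t(0,M\delta_{x_L})=\frac{(\alpha)_M}{M!}\,e^{-\beta_0M}\,\mathcal K_t(M\delta_{x_L},0),
\]
and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LDP}}

For a constant $\beta\in(0,\beta_*)$ we have $\Lambda(\beta)<\infty$. This gives exponential tightness, and also $I(\pi)\ge\beta\pi(\Omega)-\Lambda(\beta)$, so $I$ has compact level sets. The upper bound follows from Theorem \ref{thm:pressure}, Chebyshev's inequality and the usual covering argument \cite[Section 4.5]{DZ}.

For the lower bound, fix $\pi\in\mathcal M$ and a neighborhood $O$ of $\pi$.

\emph{Step 1: splitting $\pi$ into a tilted part and condensates.} Let $f_1,\dots,f_n\ge0$ be a smooth partition of unity on $\Omega$, with non-empty supports of diameter at most $\delta$. Choose distinct interior points $u_i\in\operatorname{supp}f_i$. For $p=\sum_ip_if_i$, with all $p_i<\beta_*$, and $\eps>0$, consider
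\[
\sum_ip_i\big(\pi(f_i)+\eps\big)-\Lambda(p)+\eps\sum_i\log(\beta_*-p_i).
\]
By \eqref{eq:mono}, $\Lambda\ge-\alpha\log(1+\theta_*)$. So this function attains its maximum in $(-\infty,\beta_*)^n$. By Theorem \ref{thm:pressure}(c), at the maximizer $p$ we have
\[
\pi(f_i)+\eps=r_i+m_i,\qquad r_i=\frac{\partial\Lambda}{\partial p_i}(p),\qquad m_i=\frac\eps{\beta_*-p_i}>0 .
\]
With $J=\sum_ip_ir_i-\Lambda(p)$, it follows that
\begin{equation}\label{eq:budget}
J+\beta_*\sum_im_i=\sum_ip_i\big(\pi(f_i)+\eps\big)-\Lambda(p)+n\eps\le I(\pi)+n\eps(1+\beta_*).
\end{equation}

\emph{Step 2: the tilted part.} Fix $\eps'\in(0,\eps)$. Since $d\ge2$, we can join the points $u_i$ to $\partial\Omega$ by disjoint axis-parallel polygonal arcs. We choose each arc to meet $\partial\Omega$ only at its end, in the interior of a face, at a point where $\log(1+1/\theta)<\beta_*+\eps'$. For large $N$, these arcs give paths $\Gamma_1,\dots,\Gamma_n$ as in Lemma \ref{lem:tube}, whose tubes are disjoint and not adjacent.

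Let $z=e^p$ and $A_N=\{|\pi^N(f_i)-r_i|\le\eps'\text{ for all }i\}$. By differentiability of $\Lambda$ and Chebyshev's inequality, $\mu_N^z(A_N^c)\le e^{-cN^d}$. Let $E_N$ be the event that all tubes are empty. Conditioning on $E_N$ amounts to setting $z_x=0$ on the tubes. Hence \eqref{eq:mono} gives $\mu_N^z(E_N)\ge e^{-CN}$, and so $\mu_N^z(A_N|E_N)\to1$.

By \eqref{eq:expmom}, the law $\nu_N=\mu_N^z(\,\cdot\,|A_N\cap E_N)$ has uniformly bounded one-site second moments. It also satisfies
\begin{equation}\label{eq:dens}
\nu_N\le\exp\big(N^d(J+C\eps'+o(1))\big)\,\mu_N,
\end{equation}
where $C=\sum_i|p_i|$ does not depend on $\eps'$.

\emph{Step 3: inserting the condensates.} Run the $\SIP$ from $\nu_N$ for the time $t=N^{1/2}$. Call a bond \emph{cut} if it meets a shell but no path $\Gamma_i$. When the cut bonds are removed, the process splits into independent tube processes and an \emph{outer} $\SIP$ on the complement of the tubes. On trajectories with no jump across a cut bond, the true law has density $\exp(-\int_0^t\mathcal R(\eta_s)\dd s)$ with respect to this decoupled law. Here $\mathcal R$ is the total jump rate across the cut bonds.

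By classical duality, the outer process has uniformly bounded one-site second moments at all times. For this process, the drift of $\sum_xf_i(x/N)\eta_x$ has absolute mean $O(N^{d-1})$, and the rate of its quadratic variation has mean $O(N^{d-1})$. Let $G$ be the event that the outer configuration at time $t$ satisfies $|\pi^N(f_i)-r_i|\le2\eps'$ for all $i$. Since $t=o(N)$, the probability of $G$ tends to one.

Condition the outer process on $G$ and apply Jensen's inequality, keeping the tube trajectories fixed. The conditional mean of $\mathcal R$ is at most $C\sum_{v\in\text{shells}}(1+\xi_v^2)$. Since $N\le k^2$, this is bounded by the sum of the killing rates $W$ of the tubes, provided $C_0$ is large. Lemma \ref{lem:tube} now shows that, with probability at least
\[
\exp\Big(-N^d\Big((\beta_*+\eps')\sum_im_i+o(1)\Big)\Big),
\]
the event $G$ occurs and, at time $t$, the $i$-th tube contains exactly $\lfloor m_iN^d\rfloor$ particles, all at the last site of $\Gamma_i$.

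For such a configuration, both $\pi^N$ and $\pi$ are close to $\sum_i\pi(f_i)\delta_{u_i}$. In the bounded Lipschitz distance, the error is at most $C(\delta\,\pi(\Omega)+n\eps)+o(1)$. So $\pi^N\in O$ if first $\delta$ and then $\eps$ are chosen small. By stationarity of $\mu_N$ and \eqref{eq:dens},
\[
\liminf_NN^{-d}\log\mu_N(\pi^N\in O)\ge-J-C\eps'-(\beta_*+\eps')\sum_im_i .
\]
Let $\eps'\to0$, use \eqref{eq:budget}, and let $\eps\to0$. This proves the lower bound.

\emph{Step 4: the singular part.} It is immediate from \eqref{eq:I} that
\begin{equation}\label{eq:slope}
I(\pi+\pi')\le I(\pi)+\beta_*\,\pi'(\Omega)\qquad\text{for all }\pi,\pi'\in\mathcal M.
\end{equation}
Conversely, take a test function $p$ and a constant $\beta\in(\max p,\beta_*)$. Choose a compact null set carrying almost all of $\pi_{\rm s}$. Raise $p$ continuously to $\beta$ on this set, without exceeding $\beta$ and without changing $p$ outside a small neighborhood of the set. By Theorem \ref{thm:pressure}(b), the change in $\Lambda(p)$ is arbitrarily small. Hence $I(\pi)\ge I(\pi_{\rm ac})+\beta_*\pi_{\rm s}(\Omega)$.\qed

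\section{Explicit formulas for two reservoirs}\label{sec:slab}

Let $\Omega=[0,1]\times\T^{d-1}$, with $\theta=\theta_L$ on the left face and $\theta=\theta_R>\theta_L$ on the right face. Call a function or measure \emph{layered} if it is invariant under the translations of $\T^{d-1}$, and identify it with an object on $[0,1]$.

Let $\mathcal T$ be the set of $\tau\in C^1([0,1])$ with $\tau'>0$, $\tau(0)=\theta_L$ and $\tau(1)=\theta_R$. The free energy predicted in one dimension \cite{BGL,CFFGR} is
\begin{equation}\label{eq:BGL}
I_1(\rho)=\inf_{\tau\in\mathcal T}\int_0^1\Big\{\rho\log\frac\rho{\alpha\tau}-(\alpha+\rho)\log\frac{\alpha+\rho}{\alpha(1+\tau)}-\alpha\log\frac{\tau'}{\theta_R-\theta_L}\Big\}\dd u
\end{equation}
for densities $\rho\ge0$. We set $I_1=\infty$ on measures without a density.

\begin{theorem}[\textsc{layered profiles}]\label{thm:slab}
\leavevmode
\begin{enumerate}
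\item For every $d\ge1$ and every continuous layered $p$ with $\max p<\beta_*$,
\begin{equation}\label{eq:P1}
\Lambda(p)=\alpha\,\sup_{\tau\in\mathcal T}\int_0^1\Big\{\log\frac{\tau'}{\theta_R-\theta_L}-\log\big(1-\tau(e^p-1)\big)\Big\}\dd u .
\end{equation}
\item For $d\ge2$, the restriction of the rate function $I$ to layered measures is the lower semicontinuous convex envelope of $I_1$.
\item For $d\ge2$ and every $m>0$, there is a bounded layered density $\rho$, at $L^1$ distance $m$ from the stationary profile, with $I(\rho)<I_1(\rho)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The action $\mathcal A_g$ is convex and invariant under the translations of $\T^{d-1}$. Averaging over these translations, we may restrict \eqref{eq:var} to layered paths. So $\Lambda(p)$ does not depend on $d$, and we take $d=1$.

Choose $\vt>\theta_R$, so that the boundary densities $g_L=\theta_L/\vt$ and $g_R=\theta_R/\vt$ lie in $(0,1)$. By \cite{DLS} (see also \cite{BDGJL,BG}), the steady state of the one-dimensional $\SEP$ satisfies a large deviation principle on $\{0\le\gamma\le1\}$ with rate function
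\[
\sup_{F\in\mathcal T/\vt}\int_0^1\Big\{\gamma\log\frac\gamma F+(1-\gamma)\log\frac{1-\gamma}{1-F}+\log\frac{F'}{g_R-g_L}\Big\}\dd u .
\]
The integral is convex and lower semicontinuous in $\gamma$, which ranges over a weakly compact set. It is concave in $\varphi=\log(F/(1-F))$, because the terms containing $\varphi$ are $(1-\gamma)\varphi-\log(1+e^\varphi)+\log\varphi'$. Varadhan's lemma and the minimax theorem give
\[
\Lambda_g^{\SEP}(h)=\inf_{F\in\mathcal T/\vt}\int_0^1\Big\{\log\big(1+F(e^h-1)\big)-\log\frac{F'}{g_R-g_L}\Big\}\dd u .
\]
Inserting this into \eqref{eq:recip}, with $\tau=\vt F$, yields \eqref{eq:P1}.

(b) Since $\Lambda$ is convex and translation invariant, for layered $\pi$ the supremum in \eqref{eq:I} may be restricted to layered $p$. Optimizing pointwise in $\rho$ shows that the Legendre transform of $I_1$ equals \eqref{eq:P1} if $\max p<\beta_*$. It is infinite if $\max p>\beta_*$, because $\tau$ may then be chosen with $\tau(e^p-1)>1$ on an interval. A function with $\max p=\beta_*$ can be replaced by $p-\eps$ with $\eps\downarrow0$. Hence $I$ is the double Legendre transform of $I_1$.

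(c) Let $\bar\rho(u)=\alpha(\theta_L+u(\theta_R-\theta_L))$ be the stationary profile, and $\rho_\eps=\bar\rho+\frac m\eps\1_{[0,\eps]}$. Since $I(\bar\rho)=0$, inequality \eqref{eq:slope} gives $I(\rho_\eps)\le\beta_*m$.

The first two terms in \eqref{eq:BGL} have a non-negative sum. For $\rho=\rho_\eps$, its integral over $[0,\eps]$ is at least $m\log(1+1/\tau(\eps))-O(\eps\log\frac1\eps)$. Apply Jensen's inequality to the last term, on $[0,\eps]$ and on $[\eps,1]$ separately. This gives
\[
\liminf_{\eps\to0}I_1(\rho_\eps)\ge\min_{\theta_L\le s<\theta_R}\Big\{m\log\Big(1+\frac1s\Big)+\frac\alpha2\log\frac{\theta_R-\theta_L}{\theta_R-s}\Big\}>\beta_*m .\qedhere
\]
\end{proof}

\begin{remark}[\textsc{dimension one}]
Theorem \ref{thm:pressure} and the upper bound of Theorem \ref{thm:LDP} hold also for $d=1$. The proof of the lower bound does not, and we make no claim about it in that case.
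\end{remark}

\appendix
\section{Estimates for a semilinear heat equation}\label{app}

\begin{lemma}\label{lem:pde}
Let $a_0$ be smooth and vanish near $\partial\Omega$. Let $\kappa:[0,T]\times\Omega\to[-1,1]$ be piecewise constant in time, smooth in space, and zero near $\partial\Omega$. Then
\[
\partial_ta=\Delta a+\kappa|\nabla a|^2,\qquad a|_{\partial\Omega}=0,\qquad a(0,\cdot)=a_0
\]
has a solution on $[0,T]$, smooth on each time interval on which $\kappa$ is constant. It satisfies
\begin{gather*}
\|a_t\|_\infty\le Ce^{-ct},\qquad\|\nabla a_t\|_\infty\le C,\\
\|a_{t+s}-a_t\|_\infty\le C_T\,s^{3/4},\qquad\|\nabla a_{t+s}-\nabla a_t\|_\infty\le C_T\,s^{1/4}.
\end{gather*}
The constants $c,C>0$ depend only on $a_0$ and $\Omega$, and $C_T$ depends in addition on $T$.
\end{lemma}

\begin{proof}
Extend $a_0$ and $\kappa$ to periodic functions on $\R^d$ by odd reflection across the faces. The periodic problem has a unique local solution, smooth in space. By uniqueness it is odd, so it vanishes on $\partial\Omega$. It exists as long as its gradient stays bounded.

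The functions $e^{\pm a}$ are subsolutions of the heat equation in $\Omega$ with boundary value $1$. This gives the exponential decay.

For the gradient we use the two-point maximum principle of Ishii and Lions \cite{IL}. Choose $L$ so large that $a_0(u)-a_0(v)\le\sigma(|u-v|)$ for all $u,v$, where $\sigma(r)=\log(1+Lr)$. Suppose that $a_t(u)-a_t(v)-\sigma(|u-v|)$ had a positive maximum over a compact time interval. It would be attained with $t>0$ and $u\ne v$. At that point $|\nabla a_t(u)|=|\nabla a_t(v)|=\sigma'$. Move $u$ and $v$ in opposite directions along $u-v$, and together in the orthogonal directions. The second order conditions give $\Delta a_t(u)-\Delta a_t(v)\le4\sigma''$. The left time derivative is then at most $4\sigma''+2(\sigma')^2=-2(\sigma')^2<0$, a contradiction. Hence $|\nabla a|\le L$.

The source term is now bounded by $L^2$. The last two estimates follow from Duhamel's formula and the heat kernel bounds
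\begin{align*}
\|(e^{s\Delta}-1)e^{r\Delta}f\|_\infty&\le C(s/r)^{3/4}\|f\|_\infty,\\
\|\nabla(e^{s\Delta}-1)e^{r\Delta}f\|_\infty&\le Cr^{-1/2}(s/r)^{1/4}\|f\|_\infty.\qedhere
\end{align*}
\end{proof}

\end{document}
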